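\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,width=16cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rmk*}{Remark}

\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\veps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Mod}{Mod}

\title[Extreme value theorems for geodesics]{Extreme value theorems for geodesics in locally symmetric spaces and in moduli space}
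\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the limit distributions behind the logarithm laws of Kleinbock--Margulis and of Masur. On every irreducible non-compact locally symmetric space of finite volume, the maximal distance reached by a random geodesic converges in law, after centering, to an explicit mixture of Gumbel distributions. The mixture is itself a Gumbel distribution exactly in rank one. Every partially hyperbolic $\R^d$-action on the associated homogeneous space obeys a Gumbel law. On the moduli space of Riemann surfaces, we prove a Gumbel law for a random ray in \emph{every} Teichm\"uller disc. This rests on a Poisson law for the cylinder directions of an arbitrary flat surface, which we deduce from a law of large numbers without any mixing estimate.
\end{abstract}

\maketitle

\section{Introduction}

A logarithm law says how far a typical geodesic $\gamma$ travels into the ends of a space of finite volume: $\limsup_{t\to\infty} d(o,\gamma(t))/\log t$ is almost surely a positive constant. Sullivan \cite{Sul82} proved this for hyperbolic manifolds, and Kleinbock and Margulis \cite{KM99} for locally symmetric spaces of any rank. Masur \cite{Mas93} proved it for moduli space, for almost every ray in each Teichm\"uller disc.

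An \emph{extreme value theorem} (EVT) goes one order further and gives the limit distribution of the centered maximal distance. Pollicott \cite{Pol09} obtained an EVT for the modular surface from the theorem of Galambos \cite{Gal72} on the largest continued fraction digit. Kim, Lee and Lim \cite{KLL26} treated the two cusps of the theta group by constructing a continued fraction adapted to that surface. In this article, we prove the EVTs that correspond to the laws of Kleinbock--Margulis and of Masur. No symbolic coding is used.

\subsection{Extreme value theorem for locally symmetric spaces.}
Let $G$ be a connected semisimple Lie group with trivial center and no compact factors. Let $K$ be a maximal compact subgroup, with Cartan decomposition $\fg=\fk\oplus\fp$, and give $S=G/K$ the metric defined by a multiple of the Killing form. Let $\Gamma<G$ be an irreducible non-uniform lattice, and put
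$$\M=\Gamma\backslash S,\qquad \X=\Gamma\backslash G.$$
We denote by $\mu$ the invariant probability measure on $\X$, by $\fp^1$ the unit sphere of $\fp$, and by $d\xi$ the uniform probability measure on $\fp^1$. Fix $o\in\M$. Definition~\ref{de:sigma} attaches to $(\M,o)$ a number $\kappa>0$, the slowest rate at which the volumes of cuspidal horospheres decay, and a finite measure $\sigma$ on $\fp^1$, which records the volumes and the normal directions of the horospheres having this rate.

\begin{thm}\label{thm:1}
Let $m$ be the Liouville probability measure on $T^1\M$, or the uniform probability measure on the unit tangent sphere at any point of $\M$. Let $\gamma^v$ be the geodesic determined by $v$. For every $y\in\R$,
$$\lim_{T\to\infty} m\Big\{v:\max_{0\le t\le T}d_\M(o,\gamma^v(t))\le\frac{\log T+y}{\kappa}\Big\}=\int_{\fp^1}\exp\big(-c(\xi)e^{-y}\big)\,d\xi,$$
where
$$c(\xi)=\int_{\fp^1}\max\{\langle\xi,\omega\rangle,0\}\,d\sigma(\omega)>0.$$
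The limit is a Gumbel distribution if and only if $S$ has rank one.
\end{thm}

For the theta group, with $o$ the image of $i$, we have $\kappa=1$, and $\sigma$ is uniform of mass $(2+2)/\pi$. Thus $c=4/\pi^2$, which is the constant of \cite{KLL26}.

We deduce Theorem~\ref{thm:1} from a statement about group actions. A continuous homomorphism $t\mapsto a_t$ from $\R^d$ to $G$ is \emph{partially hyperbolic} if, for every $t\ne0$, $\Ad(a_t)$ has an eigenvalue of modulus different from $1$.

\begin{thm}\label{thm:2}
Let $a:\R^d\to G$ be partially hyperbolic. There is $c(a)\in(0,\infty)$, given by \eqref{eq:ca}, such that for every probability measure $\lambda\ll\mu$ and every $y\in\R$,
$$\lim_{T\to\infty}\lambda\Big\{x\in\X:\max_{t\in[0,T]^d}d_\M(o,xa_tK)\le\frac{d\log T+y}{\kappa}\Big\}=\exp\big(-c(a)e^{-y}\big).$$
\end{thm}

The proof has three ingredients:
\begin{enumerate}
\item far from $o$, the distance function is close to a single Busemann function, outside a set of small relative volume;
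\item the decay of spherical matrix coefficients, which controls clusters of high values;
\item an average along a contracted unipotent subgroup, which separates one block of time from all distant later blocks at once.
\end{enumerate}

\subsection{Extreme value theorem for Teichm\"uller discs.}
Let $\M_{g,n}$, with $3g-3+n\ge1$, be the moduli space of Riemann surfaces of genus $g$ with $n$ punctures. Let $d_{\mathcal T}$ be its Teichm\"uller metric, and fix $X_0\in\M_{g,n}$. Let $q$ be a holomorphic quadratic differential of area one on a surface in $\M_{g,n}$. For $\theta\in\R/\pi\Z$, let $q_\theta$ be the flat surface $q$ rotated so that the direction $\theta$ becomes vertical. Put $g_t=\mathrm{diag}(e^t,e^{-t})$, and let $X_\theta(t)$ be the Riemann surface underlying $g_tq_\theta$. The curves $X_\theta$ are the unit speed rays from the center of the Teichm\"uller disc of $q$. We write $\PP$ and $\EE$ for probability and expectation when $\theta$ is uniformly distributed.

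\begin{thm}\label{thm:3}
For every $q$ there is $c\in(0,\infty)$, depending only on $X_0$ and on the closure of the $\SL$-orbit of $q$ in its stratum, such that for every $y\in\R$,
$$\lim_{T\to\infty}\PP\Big\{\max_{0\le t\le T}d_{\mathcal T}(X_0,X_\theta(t))\le\frac{\log T+y}{2}\Big\}=\exp\big(-ce^{-y}\big).$$
\end{thm}

The number $c$ is a Siegel--Veech constant; see \eqref{eq:SV}. Integrating over $q$ gives the same law for every ergodic $\SL$-invariant probability measure, and in particular for the Masur--Veech measures. The role of Galambos' theorem is played by a Poisson law, which applies for instance to the periodic directions of any rational billiard table.

\begin{thm}\label{thm:4}
Let $\theta_j$ run over the directions in which $q$ has a cylinder, and let $r_j$ be the largest modulus of a cylinder in direction $\theta_j$. As $T\to\infty$, the random set
$$\Big\{\Big(\frac{\log(1/r_j)}{2T},\ T\,\frac{\theta-\theta_j}{r_j}\Big):r_j\le1\Big\}\subset[0,\infty)\times\R$$
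converges in distribution to a Poisson process of constant positive intensity. The intensity depends only on the orbit closure of $q$.
\end{thm}

Here and below, $\theta-\theta_j$ is taken in $(-\pi/2,\pi/2]$. The method of Theorem~\ref{thm:2} does not apply to a single Teichm\"uller disc, since the available equidistribution theorems \cite{EMM15,CE15} carry no rate. We show instead that a law of large numbers for excursions of \emph{bounded} depth already forces Poisson statistics for the deepest ones (Proposition~\ref{pr:poisson}). We also compute $d_{\mathcal T}(X_0,\cdot)$ along deep excursions with an error tending to zero (Proposition~\ref{pr:dist}). A bounded error, which suffices for a logarithm law, would not determine a limit distribution.

Besides \cite{Pol09,KLL26}, EVTs for geodesics were known for cuspidal windings of essentially free Fuchsian groups \cite{JKS13}, for real hyperbolic manifolds of finite volume \cite{DFL22}, for some Bianchi orbifolds \cite{BP24}, and for quotients of trees \cite{KL21}. Dolgopyat, Fayad and Liu \cite{DFL22} also gave a Poisson criterion based on multiple exponential mixing, with applications to the space of lattices. For general $G$ and $\Gamma$, the problem was studied by Kirsebom \cite{Kir15}, who obtained upper and lower bounds for the law of the maximal distance along lacunary sequences of times. Bj\"orklund and Gorodnik \cite{BG22} proved limit laws for higher rank diagonal actions on the space of lattices, again along sparse sets of times; see also \cite{GO26}. Theorem~\ref{thm:2} has no sparseness assumption. Unipotent flows behave differently \cite{MP24,MSY25} and are not treated here.

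For flat surfaces, Masur's law has been complemented by almost sure results, such as Khinchin-type theorems \cite{MTW15} and strong laws for sums of excursions \cite{Gad17}. We know of no earlier EVT for the distance function in higher rank, or for the Teichm\"uller distance when $3g-3+n\ge2$, even with respect to the Masur--Veech measure.

\medskip
Section~\ref{sec:2} describes the distance function in the cusps of $\M$, and Section~\ref{sec:3} proves Theorems~\ref{thm:1} and~\ref{thm:2}. The remaining sections are independent of these two. Section~\ref{sec:4} expresses the Teichm\"uller distance through flat cylinders, Section~\ref{sec:5} proves the Poisson law, and Section~\ref{sec:6} derives Theorem~\ref{thm:3}. The letter $C$ denotes constants that may change from line to line.

\section{The distance function in the cusps of $\M$}\label{sec:2}

Fix a lift $\tilde o\in S$ of $o$, and put $D(z)=d_S(z,\Gamma\tilde o)$. We regard $D$ also as a function on $\M$ and on $\X$. For $g\in G$ and $\omega\in\fp^1$, let
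$$|g|=d_S(K,gK),\qquad h_\omega(g)=\lim_{s\to\infty}\big(s-d_S(gK,\exp(s\omega)K)\big).$$

\subsection{Reduction theory}
If $S$ has rank at least two, then $\Gamma$ is arithmetic for a $\mathbb Q$-structure on $G$ \cite{Mar91}, and we let $\mathscr P$ be the set of maximal proper rational parabolic subgroups. In rank one, $\mathscr P$ is the set of stabilizers of the parabolic fixed points of $\Gamma$.

The one-dimensional split component of $P\in\mathscr P$ determines a point $\xi_P\in\partial S$ with stabilizer $P$. Let $f^P_s:S\to S$ move every point a distance $s$ along the geodesic towards $\xi_P$. Let $h_P$ be a Busemann function at $\xi_P$, with the sign for which $h_P\circ f_s^P=h_P+s$. Let $N_P$ be the unipotent radical of $P$, and $\Gamma_P=\Gamma\cap P$. We use the following classical facts; see \cite{Bor69,BS73} for arithmetic groups and \cite{GR70} for rank one.

\begin{itemize}
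\item[(R1)] The set $\mathscr P$ consists of finitely many $\Gamma$-conjugacy classes. The group $\Gamma_P$ preserves $h_P$ and has finite covolume on its level sets, and $\Gamma\cap N_P$ is cocompact in $N_P$. The function $h_P$ is bounded above on each $\Gamma$-orbit. The map $f^P_s$ multiplies volumes by $e^{-\kappa_Ps}$, where $\kappa_P>0$.
\item[(R2)] The space $\M$ is covered by the images of finitely many Siegel sets
$$\{f^{P_1}_{s_1}\cdots f^{P_r}_{s_r}(z):z\in\Omega,\ s_1,\dots,s_r\ge0\}.$$
Here $\Omega\subset S$ is compact, and $P_1,\dots,P_r\in\mathscr P$ contain a common minimal rational parabolic subgroup ($r=1$ in rank one). The flows $f^{P_i}$ commute, and $f^{P_1}_{s_1}\cdots f^{P_r}_{s_r}$ moves every point a distance $\|\sum s_i\omega_i\|$, for some linearly independent $\omega_i\in\fp^1$.
\item[(R3)] Let $P,P'\in\mathscr P$, and let $\Omega\subset S$ be compact. There is $s_0$ such that, if $s,s'\ge s_0$, $\gamma\in\Gamma$ and $\gamma f^P_s(\Omega)$ meets $f^{P'}_{s'}(\Omega)$, then $\gamma P\gamma^{-1}=P'$.
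\end{itemize}
Property (R3) holds because $\Gamma$ acts properly on the Borel--Serre bordification, in which $f^P_s(\Omega)$ converges to a compact subset of the face of $P$.

\begin{defn}\label{de:sigma}
Normalize $h_P$ by $\sup_{\Gamma\tilde o}h_P=0$, and put $Y_P=\Gamma_P\backslash\{h_P=0\}$. Let $\kappa=\min_P\kappa_P$, and let $\mathscr P_0$ be a set of representatives of the conjugacy classes with $\kappa_P=\kappa$. Let $\omega_P\in\fp^1$ be the direction from the point $K\in S$ to $\xi_P$, and let $\sigma_P$ be the $K$-invariant probability measure on $\Ad(K)\omega_P$. We define
$$\sigma=\sum_{P\in\mathscr P_0}\frac{\vol(Y_P)}{\vol(\M)}\,\sigma_P.$$
\end{defn}

\subsection{The tail of the distance function}

\begin{lem}\label{le:buse}
Let $P\in\mathscr P$, let $\Omega\subset S$ be compact, and let $\rho>0$. As $s\to\infty$, $D-h_P$ tends to $0$ uniformly on the $\rho$-neighborhood of $f_s^P(\Omega)$.
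\end{lem}

\begin{proof}
Since $h_P$ is $1$-Lipschitz and nonpositive on $\Gamma\tilde o$, we have $D\ge h_P$. Given $\veps>0$, choose $o'\in\Gamma\tilde o$ with $h_P(o')>-\veps$. As $s\to\infty$, the quantity $d_S(o',f^P_sz)-s$ decreases to $h_P(z)-h_P(o')$, uniformly on $\Omega$ by Dini's theorem. Hence $D\le h_P+2\veps$ on $f_s^P(\Omega)$ for large $s$.

It remains to find a compact set $\Omega'$, independent of $s$, such that the $\rho$-neighborhood lies in $\Gamma_Pf^P_s(\Omega')$. We have $G=PK$ and $P=N_PL_P$, where $L_P$ centralizes $\omega_P$, and $f^P_s(pK)=p\exp(s\omega_P)K$ for $p\in P$. A point of the neighborhood has the form
$$p\exp(s\omega_P)\,nl\,K=n'\,pl\exp(s\omega_P)K,$$
with $n,n'\in N_P$, and with $p\in P$ and $l\in L_P$ in fixed compact sets. An element of $\Gamma\cap N_P$ moves $n'$ into a fixed compact set.
\end{proof}

Given compact sets $\Omega_P\subset Y_P$ for $P\in\mathscr P_0$, we call the image in $\M$ of $\bigcup_P\bigcup_{s\ge0}f^P_s(\Omega_P)$ a \emph{tube}.

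\begin{lem}\label{le:tube}
For every $\veps>0$ there is a tube $\mathcal U$ such that $\vol(\{D>R\}\setminus\mathcal U)\le\veps e^{-\kappa R}$ for all large $R$.
\end{lem}

\begin{proof}
Cover a Siegel set by the cells $f^{P_1}_{n_1}\cdots f^{P_r}_{n_r}(\Omega')$, where $n_i\in\Z_{\ge0}$ and $\Omega'$ is compact. A cell has volume at most $C\exp(-\sum\kappa_{P_i}n_i)$, and $D\le\|\sum n_i\omega_i\|+C$ on it. By symmetry, it suffices to consider the cells with $n_1\ge n_2\ge\dots\ge n_r$. Put $n'=n_2+\dots+n_r$. If $r\ge2$, then $\|\omega_1+\omega_2\|<2$ and $n_2\ge n'/r$. Splitting off the term $n_2(\omega_1+\omega_2)$, we find a constant $\eta>0$ with
$$\Big\|\sum n_i\omega_i\Big\|\le n_1+(1-\eta)n'.$$
This also holds for $r=1$, with $n'=0$.

A cell meeting $\{D>R\}$ therefore satisfies both $n_1\ge R-C-(1-\eta)n'$ and $n_1\ge(R-C)/r$. For fixed $n_2,\dots,n_r$, the total volume of these cells is at most
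$$Ce^{-\kappa R}\,e^{-\kappa\eta n'}\,e^{-(\kappa_{P_1}-\kappa)R/r}.$$
This is summable over $n_2,\dots,n_r$. If $\kappa_{P_1}>\kappa$, the sum is $o(e^{-\kappa R})$. If $\kappa_{P_1}=\kappa$, the terms with $n'>n_0$ contribute an arbitrarily small multiple of $e^{-\kappa R}$ once $n_0$ is large. The remaining cells lie in $\bigcup_{s\ge0}f^{P_1}_s(\Omega'')$ for a compact set $\Omega''$. Up to a bounded set, their image lies in a tube.
\end{proof}

\begin{prop}\label{pr:tail}
For every nonempty compact set $B\subset G$,
$$\lim_{R\to\infty}e^{\kappa R}\mu\Big\{x:\max_{b\in B}D(xb)>R\Big\}=\frac1\kappa\int_{\fp^1}\exp\Big(\kappa\max_{B}h_\omega\Big)\,d\sigma(\omega).$$
\end{prop}

\begin{proof}
Take a tube as in Lemma~\ref{le:tube}. The event implies $D(x)>R-\max_B|b|$, so its part lying outside the tube has measure $O_B(\veps e^{-\kappa R})$.

In the tube, only large $s$ contribute when $R$ is large. By (R3), the triples $(P,z,s)$ with $z\in\Omega_P$ and $s$ large parametrize this part of the tube injectively, and the volume element is $e^{-\kappa s}dz\,ds$. For $x=\Gamma g$ with $gK=f_s^P(z)$, let $\omega\in\fp^1$ be defined by $g\exp(t\omega)K\to\xi_P$ as $t\to\infty$. Replacing $g$ by $gk$ replaces $\omega$ by $\Ad(k)^{-1}\omega$. Thus, given $(P,z,s)$, the law of $\omega$ is $\sigma_P$. Moreover $h_P(gbK)=s+h_\omega(b)$, so Lemma~\ref{le:buse} gives
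$$\max_{b\in B}D(xb)=s+\max_Bh_\omega+o(1),$$
uniformly as $s\to\infty$. Integrating in $s$, we find that the tube contributes
$$(1+o(1))\,\frac{e^{-\kappa R}}{\kappa}\sum_{P\in\mathscr P_0}\frac{\vol(\Omega_P)}{\vol(\M)}\int\exp\Big(\kappa\max_Bh_\omega\Big)\,d\sigma_P(\omega).$$
Now let $\veps\to0$, enlarging the sets $\Omega_P$ so that they exhaust $Y_P$.
\end{proof}

\section{Extreme value theorem on $\Gamma\backslash G$}\label{sec:3}

\subsection{Mixing estimates}
Extend the inner product of $\fp$ to the Cartan inner product on $\fg$, and let $d_G$ be the associated left-invariant metric. A function $F$ on $\X$ is \emph{$\Lambda$-Lipschitz} if $|F(xg)-F(x)|\le\Lambda d_G(e,g)$ for all $x$ and $g$. Let $\Upsilon=1-\sum Y_i^2$, where $(Y_i)$ is an orthonormal basis of $\fk$. By \cite[Theorems~1.12 and~3.4]{KM99}, there are $C,\delta>0$ and $l\in\mathbb N$ such that, for all smooth vectors $F_1,F_2\in L^2(\mu)$ and all $g\in G$,
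\begin{equation}\label{eq:KM}
\Big|\int F_1(x)F_2(xg)\,d\mu-\int F_1\,d\mu\int F_2\,d\mu\Big|\le Ce^{-\delta|g|}\,\|\Upsilon^lF_1\|_2\,\|\Upsilon^lF_2\|_2.
\end{equation}
By approximation, \eqref{eq:KM} holds for all $K$-invariant $F_1,F_2\in L^2(\mu)$, with $\|F_1\|_2\|F_2\|_2$ on the right.

Fix a partially hyperbolic $a:\R^d\to G$. Decompose $\fg=\bigoplus_\chi\fg_\chi$ over linear forms $\chi$ on $\R^d$, so that the eigenvalues of $\Ad(a_t)$ on $\fg_\chi$ have modulus $e^{\chi(t)}$. Since $\det\Ad(a_t)=1$, we have $\max_\chi\chi(t)>0$ for $t\ne0$. Since $\|\Ad(g)\|\le e^{C|g|}$, it follows that $|a_t|\ge\|t\|/C$.

Fix $\chi\ne0$ and a unit vector $Y\in\fg_\chi$, and put $u_s=\exp(sY)$. As $\mathrm{ad}\,Y$ is nilpotent, $\Ad(u_s)$ is a nonconstant polynomial in $s$. Thus
\begin{equation}\label{eq:u}
|u_s|\ge C^{-1}\log(1+|s|)-C,\qquad d_G(e,a_{-t}u_sa_t)\le C|s|(1+\|t\|)^{\dim G}e^{-\chi(t)}.
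\end{equation}
The averaging in the next lemma is borrowed from proofs of multiple mixing; compare \cite{BEG20}.

\begin{lem}\label{le:dec}
Let $\varphi:\X\to[0,1]$ be $\Lambda$-Lipschitz. Let $J\subset[-T,T]^d$ have at most $T^d$ elements, and suppose that $\chi\ge(\log T)^2$ on $J$. Then $F(x)=\prod_{t\in J}(1-\varphi(xa_t))$ satisfies
$$\int\varphi F\,d\mu=\int\varphi\,d\mu\int F\,d\mu+O_\Lambda(T^{-2d}).$$
\end{lem}

\begin{proof}
Let $s_0=\exp(\frac12(\log T)^2)$, which grows faster than any power of $T$. By \eqref{eq:u}, we have $|F(xu_s)-F(x)|\le C\Lambda T^{d+\dim G}/s_0$ for $0\le s\le s_0$. The invariance of $\mu$ gives
$$\int\varphi F\,d\mu=\int\bar\varphi F\,d\mu+O_\Lambda(T^{-2d}),\qquad\bar\varphi(x)=\frac1{s_0}\int_0^{s_0}\varphi(xu_s)\,ds.$$
Convolving $\varphi$ with a bump function at scale $\rho=T^{-2d}$ gives a smooth vector $\varphi'$ with $\|\varphi-\varphi'\|_\infty\le\Lambda\rho$ and $\|\Upsilon^l\varphi'\|_\infty\le C\rho^{-2l}$. Apply \eqref{eq:KM} to $\varphi'$ with $g=u_{s-s'}$, and integrate over $s,s'\in[0,s_0]$. By \eqref{eq:u}, there is $\delta'>0$ such that
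$$\Big\|\bar\varphi-\int\varphi\,d\mu\Big\|_2\le2\Lambda\rho+C\rho^{-2l}s_0^{-\delta'}=O_\Lambda(T^{-2d}).$$
Since $0\le F\le1$, the lemma follows.
\end{proof}

\subsection{A Gumbel law for Lipschitz observables}
The proof of the next theorem combines the blocks of Pickands' double sum method \cite{Pic69} with a telescoping argument in the manner of Collet \cite{Col01}.

\begin{thm}\label{th:crit}
Let $\Delta:\X\to\R$ be Lipschitz, and put $M_B(x)=\max_{t\in B}\Delta(xa_t)$ for compact $B\subset\R^d$. Suppose that, for some $\kappa>0$ and every integer $L\ge1$, the limit
$$H(L)=\lim_{R\to\infty}e^{\kappa R}\mu\{M_{[0,L]^d}>R\}$$
exists in $(0,\infty)$. Then $c=\lim_{L\to\infty}H(L)/L^d$ exists in $(0,\infty)$, and for every probability measure $\lambda\ll\mu$ and every $y\in\R$,
$$\lim_{T\to\infty}\lambda\{M_{[0,T]^d}\le(d\log T+y)/\kappa\}=\exp(-ce^{-y}).$$
\end{thm}

\begin{proof}
\emph{Step 1: pairs of high values.} Put $p=e^{-\kappa R}$, and $B_n=n+[0,1]^d$ for $n\in\Z^d$. If $M_{B_n}(x)>R$, then $xa_n$ lies in the $K$-invariant set $\{\Delta>R-C\}K$. This set is contained in $\{\Delta>R-C'\}$, so its measure is $O(p)$. By \eqref{eq:KM}, with a new $\delta>0$,
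\begin{equation}\label{eq:pair}
\mu\{M_{B_n}>R,\ M_{B_{n'}}>R\}\le C\big(p^2+pe^{-\delta\|n-n'\|}\big).
\end{equation}

\emph{Step 2: the constant.} Covering one cube by others gives $H(L')\le\lceil L'/L\rceil^dH(L)$. Hence $H(L)/L^d$ converges to its infimum $c$. Choose $L_0$ so that $C\sum_{0\ne n\in L_0\Z^d}e^{-\delta\|n\|}\le H(1)/2$. Apply Bonferroni's inequality and \eqref{eq:pair} to the cubes $B_n$ with $n\in L_0\{0,\dots,k-1\}^d$. This gives $H(kL_0)\ge k^dH(1)/2$, so $c>0$.

\emph{Step 3: the limit for $\lambda=\mu$.} Let $R=(d\log T+y)/\kappa$, so that $p=T^{-d}e^{-y}$. Fix $L$ and $\veps>0$, and put
$$\varphi=\min\big\{1,\ \veps^{-1}\max\{M_{[0,L]^d}-R,0\}\big\},\qquad\beta=\int\varphi\,d\mu.$$
The Lipschitz constant of $\varphi$ is bounded independently of $T$. Let $t_1,\dots,t_N$, where $N=\lfloor T/L\rfloor^d$, be the points of $L\Z^d$ with $t_i+[0,L]^d\subset[0,T]^d$. Order them so that $\chi(t_i)$ is nondecreasing. Put
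$$\varphi_i(x)=\varphi(xa_{t_i}),\qquad Z_i=\int\prod_{j\ge i}(1-\varphi_j)\,d\mu,\qquad Z_{N+1}=1.$$
Then $Z_{i+1}-Z_i=\int\varphi_i\prod_{j>i}(1-\varphi_j)\,d\mu$. Let $I_i$ be the set of $j>i$ with $\chi(t_j-t_i)<(\log T)^2$. It has $O(T^{d-1}(\log T)^2)$ elements. We delete the factors with $j\in I_i$, apply Lemma~\ref{le:dec}, and restore these factors. This yields
$$|Z_i-(1-\beta)Z_{i+1}|\le\sum_{j\in I_i}\Big(\int\varphi_i\varphi_j\,d\mu+\beta^2\Big)+O_{L,\veps}(T^{-2d}).$$
The sum of $e^{-\delta\|n-n'\|}$ over the integer points $n$ inside and $n'$ outside $[0,L)^d$ is $O(L^{d-1})$. By \eqref{eq:pair}, the right-hand side above is therefore at most $CL^{d-1}p+o(T^{-d})$, uniformly in $i$, with $C$ independent of $L$ and $\veps$. Summing over $i$, we get
$$|Z_1-(1-\beta)^N|\le Ce^{-y}/L+o(1).$$
By hypothesis, all limit points of $N\beta$ lie between $e^{-y-\kappa\veps}H(L)/L^d$ and $e^{-y}H(L)/L^d$. The part of $[0,T]^d$ outside the $N$ blocks is covered by $O_L(T^{d-1})$ unit cubes, so
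$$\mu\{M_{[0,T]^d}\le R\}\le Z_1\le\mu\{M_{[0,T]^d}\le R+\veps\}+o(1).$$
Let $T\to\infty$ and then $L\to\infty$. As $y$ and $\veps$ are arbitrary, the assertion follows for $\mu$.

\emph{Step 4: change of measure} (compare \cite{Eag76}). Let $E_T=\{M_{[0,T]^d}\le R\}$. For fixed $t$, we have $\mu(E_T\triangle E_Ta_t)=O(T^{d-1}p)\to0$. So every weak-$*$ limit of $1_{E_T}$ in $L^\infty(\mu)$ is invariant under $a$. By \eqref{eq:KM} it is constant, and by Step 3 it equals $\exp(-ce^{-y})$. It remains to integrate against $d\lambda/d\mu$.
\end{proof}

\begin{rmk*}
Theorem~\ref{th:crit} also applies to $\Delta=-\log(\text{length of the shortest vector})$ on the space of unimodular lattices in $\R^n$, for a norm with unit ball $\mathcal B$. The formulas of Siegel and Rogers (see \cite{BG22} for $n\ge3$) give $\kappa=n$ and $H(L)=\vol\big(\bigcup_{t\in[0,L]^d}\mathcal Ba_{-t}\big)/2\zeta(n)$. This is the counterpart, for full orbits, of the sparse shortest vector laws of \cite{Kir15,BG22}.
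\end{rmk*}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
By Proposition~\ref{pr:tail}, Theorem~\ref{th:crit} applies to $\Delta=D$, with
\begin{equation}\label{eq:ca}
c(a)=\lim_{L\to\infty}\frac{H(L)}{L^d},\qquad H(L)=\frac1\kappa\int\exp\Big(\kappa\max_{t\in[0,L]^d}h_\omega(a_t)\Big)\,d\sigma(\omega).
\end{equation}
This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Let $a_t=\exp(t\xi)$ with $\xi\in\fp^1$. We first show that $c(a)=c(\xi)$. Define $H(L)$ by \eqref{eq:ca} for all real $L\ge0$. Since $S$ is nonpositively curved, $t\mapsto h_\omega(a_t)$ is concave. Hence the smaller of its maxima on $[0,L]$ and on $[L,L+L']$ is its value at $L$, and the larger is its maximum on $[0,L+L']$. The left-hand side of Proposition~\ref{pr:tail} does not change when $B$ is replaced by $a_LB$. Integrating over $\omega$, we conclude that
$$H(L)+H(L')=H(0)+H(L+L').$$
The continuous function $H$ is thus affine, and $c(a)=H'(0^+)$. Since $h_\omega(a_t)=t\langle\xi,\omega\rangle+o(t)$, this derivative is $c(\xi)$. In particular, $c(\xi)>0$.

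Next, we claim that Theorem~\ref{thm:2} holds for this flow when $\lambda$ is the law of $x_0k$, with $x_0\in\X$ fixed and $k$ uniform in $K$. Let $\mathfrak q$ be the sum of the eigenspaces of the symmetric operator $\mathrm{ad}\,\xi$ with nonnegative eigenvalues. Let $W$ be uniform in a small $\veps$-ball of $\mathfrak q$, independent of $k$. Since $\fg=\fk+\mathfrak q$, the law of $x_0k\exp W$ is absolutely continuous. For $t\ge0$ we have $\|\Ad(a_{-t})W\|\le\veps$, so
$$|D(x_0k\exp(W)a_t)-D(x_0ka_t)|\le\veps.$$
Letting $\veps\to0$ proves the claim.

For either choice of $m$, the random geodesic is $t\mapsto x\exp(t\xi)K$, where $\xi$ is uniform in $\fp^1$ and $x$ is independent of $\xi$. The law of $x$ is $\mu$ in the first case, and that of $x_0k$ in the second. The limit formula follows by dominated convergence.

Denote the limit by $F(y)$. In rank one, $K$ is transitive on $\fp^1$, so $c(\xi)$ is constant and $F$ is a Gumbel distribution. Conversely, suppose that $F(y)=\exp(-be^{-b'y})$ with $b,b'>0$. Comparing the tails as $y\to\infty$ gives $b'=1$ and $b=\int c(\xi)\,d\xi$. By the equality case of Jensen's inequality, $c$ is constant. Then so is $c(\xi)+c(-\xi)=\int|\langle\xi,\omega\rangle|\,d\sigma(\omega)$. The cosine transform is injective on even measures \cite[\S3.5]{Sch14}, so the even part of $\sigma$ is uniform on $\fp^1$. But it is carried by finitely many $K$-orbits, and these have positive codimension in $\fp^1$ when the rank is at least two.
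\end{proof}

\section{Cylinders and the Teichm\"uller distance}\label{sec:4}

Let $\cQ$ be the stratum of area one quadratic differentials containing $q$. The singularities of $x\in\cQ$ are its zeros and all the punctures. Let $\ell(x)$ be the length of a shortest saddle connection, and put $\Lambda(x)=2+|\log\ell(x)|$. If $X$ is the Riemann surface underlying $x$, put
$$\mathcal K(x)=\exp\big(2d_{\mathcal T}(X_0,X)\big).$$
This is the least dilatation of a quasiconformal homeomorphism between $X$ and $X_0$.

Curves and annuli are always essential and non-peripheral. A \emph{cylinder} is a maximal open annulus swept out by parallel closed flat geodesics. Its modulus is its height divided by its circumference. Parallel cylinders are disjoint, and each isotopy class contains at most one cylinder.

\subsection{The weight of a direction}

\begin{defn}
Let $\alpha_1,\dots,\alpha_k$ be disjoint, pairwise non-isotopic simple closed curves on a surface of type $(g,n)$, and let $m_1,\dots,m_k\ge0$. We define
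$$\Phi\Big(\sum m_i\alpha_i\Big)=\inf\max_i\frac{m_i}{\Mod(A_i)},$$
where the infimum is over orientation-preserving homeomorphisms $f$ onto $X_0$ and disjoint annuli $A_i\subset X_0$ isotopic to $f(\alpha_i)$. We put $\Phi(0)=0$.
\end{defn}

\begin{lem}\label{le:Phi}
The function $\Phi$ depends only on the topological type of the weighted multicurve. It is nondecreasing, homogeneous of degree one and continuous in $(m_i)\in[0,\infty)^k$. It does not change when a curve of weight zero is deleted. Finally, $C^{-1}\max m_i\le\Phi\le C\max m_i$.
\end{lem}

\begin{proof}
Topological invariance, monotonicity and homogeneity are clear. The last two imply lower semicontinuity, and an infimum of continuous functions is upper semicontinuous. Given annuli for some of the curves, we can shrink them by an arbitrarily small amount, and then place thin annuli for the other curves in the complement. Hence curves of weight zero have no effect. The final bounds hold because annuli in $X_0$ have bounded modulus and there are finitely many topological types of multicurves.
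\end{proof}

For $x\in\cQ$ and a direction $\theta$, put
\begin{equation}\label{eq:r}
r(x,\theta)=\Phi\Big(\sum_Z\Mod(Z)\,\alpha_Z\Big),
\end{equation}
where $Z$ runs over the cylinders of $x$ in direction $\theta$, and $\alpha_Z$ is the core curve of $Z$. A cylinder of modulus at least $\delta$ has circumference at most $\delta^{-1/2}$. So $r(x,\theta)$ exceeds a given positive number for only finitely many $\theta$. Let $r^{(1)}(x)\ge r^{(2)}(x)$ be the two largest values of $r(x,\cdot)$, taken in distinct directions.

\subsection{A distance formula}
Up to multiplicative constants, the next two statements go back to Minsky \cite{Min92,Min96}. We need the exact leading terms.

\begin{lem}\label{le:ann}
Let $x\in\cQ$, and let $A$ be an annulus of modulus $m$ in the underlying surface. Let $m'$ be the modulus of the cylinder of $x$ isotopic to $A$, or $0$ if there is none. Then $m\le m'+C\Lambda(x)$, where $C$ depends only on $(g,n)$.
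\end{lem}

\begin{proof}
Write $A=\{w:0<\mathrm{Re}\,w<m\}/(w\sim w+i)$, $s=\mathrm{Re}\,w$, and $x=f(w)\,dw^2$. The holomorphic function $f$ has at most $4g-4+n$ zeros. Cut $A$ along the circles $\{s=\text{const}\}$ through them. The moduli of disjoint subcylinders of a cylinder add up to at most its modulus. It therefore suffices to assume that $f$ has no zeros and that $m>C\Lambda$ for a large $C$, and to find a flat subcylinder in $A$ of modulus at least $m-C\Lambda$.

As $\int_A|f|\le1$, the mean value inequality gives $|f|<2$ for $1\le s\le m-1$. There, $u=\log(2/|f|)$ is positive and harmonic. Each circle $\{s=\text{const}\}$ has flat length at least $\ell(x)$, so it contains a point where $u\le2\Lambda$. By Harnack's inequality, $u=O(\Lambda)$ for $2\le s\le m-2$.

The mean of $u$ on these circles is affine in $s$, and its slope is $-2\pi$ times the winding number of $f$. Since $m>C\Lambda$, the winding number is zero. Thus $\log f$ is single-valued, and its derivative is $O(\Lambda)$ for $3\le s\le m-3$. Expanding in powers of $e^{2\pi w}$, we get
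$$\log f=\text{const}+O\big(\Lambda e^{-2\pi\min\{s,m-s\}}\big)\qquad(4\le s\le m-4).$$
Consequently, for some $s_0=O(\Lambda)$, we can write $\sqrt f=c_0(1+\psi')$ on the strip $s_0<s<m-s_0$. Here $c_0\ne0$ is the mean of $\sqrt f$ on the circles, and $\psi$ is a periodic holomorphic function of mean zero with $|\psi'|\le\frac12$. Hence $|\psi|\le\frac12$.

The map $w\mapsto w+\psi(w)$ is a flat coordinate, up to the factor $c_0$. It is injective on the strip, commutes with $w\mapsto w+i$, and moves points by at most $\frac12$. By Rouch\'e's theorem, its image contains the strip $s_0+1<s<m-s_0-1$. The preimage of that strip projects to a flat subcylinder of modulus $m-2s_0-2$.
\end{proof}

\begin{prop}\label{pr:dist}
We have $\mathcal K\ge r^{(1)}$ on $\cQ$. Suppose that $x_k\in\cQ$ and $T_k\to\infty$ satisfy
$$r^{(1)}(x_k)=O(T_k),\qquad r^{(2)}(x_k)=o(T_k),\qquad\Lambda(x_k)=o(T_k).$$
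Then $\mathcal K(x_k)=r^{(1)}(x_k)+o(T_k)$.
\end{prop}

\begin{proof}
A map to $X_0$ of dilatation $\mathcal K$ sends the cylinders in one direction to disjoint annuli, and divides their moduli by at most $\mathcal K$. This proves the first assertion.

For the upper bound we may pass to subsequences. It is trivial if the underlying surfaces $X_k$ stay in a compact set. So assume that they converge in the Deligne--Mumford compactification to a surface with $h\ge1$ nodes. We use plumbing coordinates \cite{HK14}. Removing small discs on both sides of each node leaves a compact bordered surface $X^*$ with marked points and $2h$ parametrized boundary circles. The surface $X_k$ is obtained from $X^*$, with a complex structure tending to the given one, by gluing in $h$ Euclidean cylinders. These have circumference $1$, heights $m_{k,i}\to\infty$ and arbitrary twists. Their core curves $\alpha_1,\dots,\alpha_h$ form a multicurve of a fixed topological type.

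Let $m'_{k,i}$ be the modulus of the cylinder of $x_k$ isotopic to $\alpha_i$, or $0$ if there is none. By Lemmas~\ref{le:Phi} and~\ref{le:ann},
$$m_{k,i}\le m'_{k,i}+o(T_k)=O(T_k).$$
Assume then that $m_{k,i}/T_k\to b_i$, and put $\Phi_0=\Phi(\sum b_i\alpha_i)$. If $b_i>0$, then $m'_{k,i}\ge(b_i-o(1))T_k$. Since $r^{(2)}(x_k)=o(T_k)$, the cylinders with $b_i>0$ are all parallel for large $k$. Lemma~\ref{le:Phi} now gives
\begin{equation}\label{eq:lower}
r^{(1)}(x_k)\ge(\Phi_0-o(1))T_k.
\end{equation}

Given $\veps>0$, choose annuli $A_1,\dots,A_h\subset X_0$ as in the definition of $\Phi_0$, with $b_i/\Mod(A_i)\le\Phi_0+\veps$. We may assume that they have disjoint closures and analytic boundaries. Identify each with a Euclidean cylinder of circumference $1$. Fix an orientation-preserving diffeomorphism from $X_0\setminus\bigcup A_i$ to $X^*$, smooth across the marked points, which respects the labels and the parametrizations of the boundary circles. As a map into $X_k$, it has bounded dilatation. Extend it over $A_i$ by an affine map onto the $i$-th glued cylinder, twisting by less than one turn. This extension has dilatation $m_{k,i}/\Mod(A_i)+O(1)$. Hence $\mathcal K(x_k)\le(\Phi_0+\veps+o(1))T_k$. Together with \eqref{eq:lower}, this completes the proof.
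\end{proof}

\section{Galambos' theorem for flat surfaces}\label{sec:5}

\subsection{From a law of large numbers to a Poisson law}
In this subsection, $\theta_1,\theta_2,\dots$ are arbitrary points of $\R/\pi\Z$, and $1\ge r_1\ge r_2\ge\cdots$ are positive numbers tending to $0$. For $0<\eta\le1$, put
$$t_j=\tfrac12\log(1/r_j),\qquad z_j(\theta)=\frac{\theta-\theta_j}{r_j},\qquad U_j^\eta=\{\theta:|z_j(\theta)|<\eta\},$$
$$N_\eta(\theta,T)=\#\{j:t_j<T,\ \theta\in U^\eta_j\},\qquad W_n(\theta)=N_1(\theta,n+1)-N_1(\theta,n).$$
We call $j$ \emph{$\eta$-crowded} if $|\theta_i-\theta_j|\le\eta r_j$ for some $i<j$.

\begin{prop}\label{pr:poisson}
Let $c>0$, and assume the following.
\begin{itemize}
\item[(A)] For every $\eta\in(0,1]$, $N_\eta(\cdot,T)/T\to2c\eta$ in $L^1$.
\item[(B)] $\sup_n\|W_n\|_{3/2}<\infty$.
\item[(C)] $\lim_{\eta\to0}\limsup_{T\to\infty}T^{-1}\sum r_j=0$, where the sum is over the $\eta$-crowded $j$ with $t_j<T$.
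\end{itemize}
Then the point process $\Pi_T=\sum_j\delta_{(t_j/T,\,Tz_j)}$ converges in distribution to the Poisson process of intensity $c$ on $[0,\infty)\times\R$.
\end{prop}

The proposition is close in spirit to the compensator criterion for Poisson convergence \cite{Bro78}, and to Zweim\"uller's limit theorems for rare events of ergodic maps \cite{Zwe18}. It involves neither a filtration nor an invariant measure. The idea is to compare each target, whose length is of order $r_j/T$, with the much longer interval $U^\eta_j$.

\begin{proof}
Taking expectations in (A) gives
\begin{equation}\label{eq:sum}
\sum_{t_j<T}r_j\sim\pi cT.
\end{equation}
Hence $\EE\,\Pi_T(E)\to c|E|$ for every bounded rectangle $E$. By Kallenberg's criterion \cite[Proposition~3.22]{Res87}, it remains to prove that $\PP\{\Pi_T(E)=0\}\to e^{-c|E|}$ for
$$E=\bigcup_{k=1}^m[u_{k-1},u_k)\times E_k,\qquad0=u_0<\dots<u_m,$$
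where each $E_k$ is a finite, possibly empty, union of subintervals of some $[-A,A]$. Constants below may depend on $E$, and we consider only indices with $t_j<u_mT$.

Put $w(u)=|E_k|$ for $u\in[u_{k-1},u_k)$, and $w(u)=0$ for $u\ge u_m$. When $t_j/T\in[u_{k-1},u_k)$, put
$$B_j=\{\theta:Tz_j(\theta)\in E_k\},\qquad w_j=|E_k|,\qquad S_j=\Big(\bigcup_{i<j}B_i\Big)^c.$$
For large $T$, the set $B_j$ has length $w_jr_j/T$. Let $\tau(\theta)=t_j/T$ for the first $j$ with $\theta\in B_j$, and let $\tau(\theta)=\infty$ if there is none. For $u\le u_m$,
\begin{equation}\label{eq:first}
\PP\{\tau<u\}=\sum_{t_j<uT}\PP(B_j\cap S_j).
\end{equation}

Fix $\eta\le\frac12$, and let $T>A/\eta$, so that $B_j\subset U_j^\eta$. Call $j$ \emph{bad} if $U^\eta_j$ meets $\partial B_i$ for some $i<j$. If $j$ is not bad, then $U_j^\eta$ is either contained in $S_j$ or disjoint from it. In both cases,
\begin{equation}\label{eq:ratio}
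\PP(B_j\cap S_j)=\frac{w_j}{2\eta T}\,\PP(U^\eta_j\cap S_j).
\end{equation}
If $j$ is bad, both sides of \eqref{eq:ratio} are at most $Cr_j/T$, with $C$ independent of $\eta$. We claim that
\begin{equation}\label{eq:bad}
\veps(\eta):=\limsup_{T\to\infty}\frac1T\sum_{j\text{ bad}}r_j\longrightarrow0\qquad\text{as }\eta\to0.
\end{equation}

Let $j$ be bad because of $i<j$. If $Ar_i/T\le\eta r_j$, then $j$ is $2\eta$-crowded, and (C) deals with these indices. Otherwise, let $n=\lfloor t_j\rfloor$. Then $U^\eta_j$ lies in the set $Y_n$, defined as the union of the $2\eta e^{-2n}$-neighborhoods of $\partial B_i$ over all $i$ with $\eta e^{-2n-2}<Ar_i/T$. Each $\partial B_i$ has a bounded number of points. Summing a geometric series for each $i$ and using \eqref{eq:sum}, we get
$$\sum_n|Y_n|\le C\sum_i\frac{r_i}T\le C.$$
By (B) and H\"older's inequality, the bad indices of this second kind satisfy
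$$\sum_j2\eta r_j\le\sum_{n\le u_mT}\int_{Y_n}W_n\,d\theta\le C\sum_{n\le u_mT}|Y_n|^{1/3}\le CT^{2/3}.$$
This proves \eqref{eq:bad}.

Now put
$$F_T(\theta,v)=\frac1{2\eta T}\sum_{t_j<vT}w_j1_{U_j^\eta}(\theta),\qquad F(v)=c\int_0^vw(u)\,du.$$
By (A), $F_T(\cdot,v)\to F(v)$ in $L^1$ for each $v$. Both functions are monotone in $v$ and constant for $v\ge u_m$, and $F$ is continuous. Hence $\sup_v|F_T-F|\to0$ in $L^1$.

We have $\theta\in S_j$ if $t_j<\tau T$, and $\theta\notin S_j$ if $t_j>\tau T$. Therefore the random variable $(2\eta T)^{-1}\sum_{t_j<uT}w_j1_{U^\eta_j\cap S_j}$ lies between the value and the right limit of $F_T$ at $v=\min\{u,\tau\}$. From \eqref{eq:first}--\eqref{eq:bad}, we obtain
$$\PP\{\tau<u\}=\EE\,F(\min\{u,\tau\})+O(\veps(\eta))+o(1).$$
Neither $\tau$ nor $F$ depends on $\eta$, so we may let $\eta\to0$. This gives
$$\PP\{\tau\ge u\}=1-c\int_0^uw(v)\,\PP\{\tau\ge v\}\,dv+o(1).$$
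Any pointwise limit $f$ of the monotone functions $u\mapsto\PP\{\tau\ge u\}$, along a subsequence, thus solves $f(u)=1-c\int_0^uwf$. Hence $f=e^{-F}$. By Helly's selection theorem, $\PP\{\Pi_T(E)=0\}=\PP\{\tau\ge u_m\}\to e^{-c|E|}$.
\end{proof}

\subsection{Cylinder directions}
Let $\cN\subset\cQ$ be the closure of the $\SL$-orbit of $q$. We use three known theorems.
\begin{itemize}
\item[(T1)] The set $\cN$ is the area one locus of a properly immersed suborbifold that is linear in period coordinates. It carries an ergodic $\SL$-invariant probability measure $\nu$ in the Lebesgue class \cite{EMM15}.
\item[(T2)] For almost every $\theta$, the measures $\frac1T\int_0^T\delta_{g_tq_\theta}\,dt$ converge weakly to $\nu$ \cite[Theorem~1.1]{CE15}.
\item[(T3)] For $\rho,\delta>0$, the saddle connections of $x\in\cQ$ have $O_{\rho,\delta}(\ell(x)^{-1-\delta})$ holonomy vectors of length at most $\rho$. For $1<\beta<2$, we have $\sup_{t\ge0}\EE\,\ell(g_tq_\theta)^{-\beta}<\infty$ \cite[Theorems~5.1 and~5.2]{EM01}.
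\end{itemize}
These are stated in the references for abelian differentials. As usual, they pass to quadratic differentials through the orientation double cover with the preimages of the punctures marked, a construction which is proper, finite-to-one, equivariant and linear in period coordinates.

In this subsection, $\Phi$ may be any function with the properties listed in Lemma~\ref{le:Phi}. With $r$ as in \eqref{eq:r}, put
$$V(x)=\{\pm r(x,\theta)^{-1/2}(\cos\theta,\sin\theta):r(x,\theta)>0\}\subset\R^2\setminus\{0\}.$$
An element $g\in\SL$ multiplies the moduli of all cylinders parallel to a unit vector $v$ by $\|gv\|^{-2}$. Since $\Phi$ is homogeneous, $V(gx)=gV(x)$.

Let $n_\rho(x)$ be the number of vectors in $V(x)$ of length at most $\rho$. Each of them is parallel to a cylinder of circumference at most $C\rho$, and so to a saddle connection of length at most $C\rho$. Hence (T3), with $\delta=\frac15$ and $\beta=\frac95$, gives
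\begin{equation}\label{eq:UI}
\sup_{t\ge0}\EE\,n_\rho(g_tq_\theta)^{3/2}<\infty.
\end{equation}

\begin{lem}\label{le:cont}
Regard $V(x)$ as a counting measure on $\R^2$, with the vague topology. Then the restriction of $V$ to $\cN$ is continuous at $\nu$-almost every point.
\end{lem}

\begin{proof}
The condition that two saddle connections are parallel is real analytic in period coordinates, and there are countably many pairs. So, by (T1), $\nu$-almost every $x$ lies on a single local branch of $\cN$ and has the following property: any two parallel cylinders of $x$ remain parallel in some neighborhood of $x$ in $\cN$.

Fix such an $x$ and $\delta>0$. The modulus of the cylinder in a given isotopy class, taken to be $0$ when there is none, varies continuously near $x$. In a small neighborhood, only finitely many classes reach modulus $\delta$, because their flat lengths are bounded. Thus, for $x'\in\cN$ close to $x$, the cylinders of $x$ of modulus at least $\delta$ persist on $x'$. They have nearly the same moduli and directions, and the same partition into parallel families. All other cylinders of $x'$ have modulus less than $\delta$. By Lemma~\ref{le:Phi}, and since there are finitely many topological types, ignoring those cylinders changes $r(x,\cdot)$ and $r(x',\cdot)$ by an amount that tends to $0$ with $\delta$, uniformly. This proves continuity at $x$.
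\end{proof}

Following Veech \cite{Vee98}, put $\widehat f(x)=\sum_{v\in V(x)}f(v)$. Suppose that $f\ge0$ is bounded and compactly supported, and that $\widehat f$ is continuous $\nu$-almost everywhere on $\cN$. Apply (T2) to the truncations of $\widehat f$, and use \eqref{eq:UI} to remove the truncation. We get
\begin{equation}\label{eq:birk}
\frac1T\int_0^T\widehat f(g_tq_\theta)\,dt\longrightarrow\int\widehat f\,d\nu<\infty\qquad\text{in }L^1(\PP).
\end{equation}
By Lemma~\ref{le:cont}, this applies to continuous $f$. So $f\mapsto\int\widehat f\,d\nu$ is an $\SL$-invariant Radon measure without mass at the origin, and there is a constant $c=c(\cN,\Phi)$ such that
\begin{equation}\label{eq:SV}
\int_\cN\widehat f\,d\nu=c\int_{\R^2}f.
\end{equation}
We have $c>0$, because every flat surface has a cylinder \cite{Mas86}. By \eqref{eq:SV}, the set $V(x)$ almost surely misses any given null set. Hence \eqref{eq:birk} also holds for indicator functions of bounded sets with null boundary.

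Let $\theta_1,\theta_2,\dots$ be the directions with $0<r(q,\theta_j)\le1$, ordered so that $r_j=r(q,\theta_j)$ is nonincreasing. Only finitely many cylinder directions are omitted.

\begin{thm}\label{th:poisson}
The process $\Pi_T$ associated with $(\theta_j,r_j)$ converges in distribution to the Poisson process of intensity $c(\cN,\Phi)$.
\end{thm}

The choice $\Phi(\sum m_i\alpha_i)=\max m_i$ gives Theorem~\ref{thm:4}.

\begin{proof}
We verify the hypotheses of Proposition~\ref{pr:poisson}. Put $\phi_j=\theta-\theta_j=r_jz_j$. The direction $\theta_j$ contributes to $V(g_tq_\theta)$ the vectors $\pm v_j(t)$, where
\begin{equation}\label{eq:v}
v_j(t)=\big(e^{t_j+t}\sin\phi_j,\ e^{t_j-t}\cos\phi_j\big).
\end{equation}

(A) As in \cite{APT16}, we compare the counting function with a Birkhoff integral. Let $f_\eta$ be the indicator function of $\Omega_\eta=\{(a,b):1\le b<e,\ |ab|<\eta\}$, a set of area $2\eta$. The vector $-v_j(t)$ never lies in $\Omega_\eta$. The product of the coordinates of $v_j(t)$ is $\sin(2\phi_j)/2r_j$. If its absolute value is less than $\eta$ and $\cos\phi_j>0$, then $v_j(t)\in\Omega_\eta$ exactly during the time interval of length one ending at $t_j+\log\cos\phi_j$. Otherwise, $v_j(t)$ never enters $\Omega_\eta$.

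If $v_j(t)\in\Omega_\eta$ for some $t\ge0$, then $|\sin\phi_j|<r_j^{1/2}$. So $\phi_j$ is small for all but a bounded number of the relevant indices. For $0<\eta'<\eta$, it follows that, uniformly in $\theta$ and $T$,
$$\int_0^{T-2}\widehat{f_{\eta'}}(g_tq_\theta)\,dt-O_{\eta,\eta'}(1)\le N_\eta(\theta,T)\le\int_0^T\widehat{f_\eta}(g_tq_\theta)\,dt+O(1).$$
Now (A) follows from \eqref{eq:birk} and \eqref{eq:SV} by letting $\eta'\to\eta$.

(B) If $\theta\in U^1_j$ and $|t-t_j|\le1$, then $\|v_j(t)\|\le e^{t-t_j}+e^{t_j-t}<4$. Hence $W_n(\theta)\le n_4(g_nq_\theta)$, and \eqref{eq:UI} applies.

(C) Let $\mathcal Z_\eta$ be the closure of the set of $x\in\cN$ for which $V(x)$ contains two distinct vectors of length less than $6$ making an angle less than $9\eta$. No two vectors of any $V(x)$ are positive multiples of each other. So $\bigcap_\eta\mathcal Z_\eta$ contains no continuity point of $V$, and $\nu(\mathcal Z_\eta)\to0$ as $\eta\to0$.

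Suppose that $j$ is $\eta$-crowded because of $i<j$, that $t_j\ge1$, that $\theta\in U_j^1$, and that $|t-t_j|\le1$. Then $t_i\le t_j$ and $|\phi_i|<2r_j\le2e^{-2}$, so $\|v_i(t)\|\le2e^{t-t_j}+e^{t_j-t}<6$. The angle between $v_i(t)$ and $v_j(t)$ is at most $e^{2t}|\tan\phi_i-\tan\phi_j|<9\eta$. Thus $g_tq_\theta\in\mathcal Z_\eta$. Summing over the $\eta$-crowded $j$ with $1\le t_j<T$, and using (B) and H\"older's inequality, we get
$$\sum_j\frac{2r_j}\pi\le\sum_{n<T}\EE\Big[W_n\int_n^{n+1}1_{\mathcal Z_\eta}(g_tq_\theta)\,dt\Big]\le CT^{2/3}\Big(\EE\int_0^{T+1}1_{\mathcal Z_\eta}(g_tq_\theta)\,dt\Big)^{1/3}.$$
Since $\mathcal Z_\eta$ is closed, (T2) bounds the right-hand side by $CT(\nu(\mathcal Z_\eta)+o(1))^{1/3}$. This proves (C).
\end{proof}

\section{Extreme value theorem on moduli space}\label{sec:6}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Let $\Phi$ be the function of Section~\ref{sec:4}, and let $c=c(\cN,\Phi)$. Put
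$$\zeta_T=\min\{|Tz_j|:t_j\le T\}.$$
By Theorem~\ref{th:poisson}, $\PP\{\zeta_T>s\}\to e^{-2cs}$ for $s>0$. Equivalently, $\PP\{1/(2\zeta_T)\le e^y\}\to\exp(-ce^{-y})$ for $y\in\R$. It therefore suffices to show that
\begin{equation}\label{eq:goal}
\frac1T\max_{0\le t\le T}\mathcal K(g_tq_\theta)-\frac1{2\zeta_T}\longrightarrow0\qquad\text{in probability}.
\end{equation}

Fix $\delta>0$. At time $t$, the direction $\theta_j$ has weight $R_j(t)=\|v_j(t)\|^{-2}$. By \eqref{eq:v}, $R_j(t)\le r_j/\sin^2\phi_j$ for $t\ge0$. The same bound holds for the finitely many omitted directions. With probability tending to $1$, their weights therefore stay below $\delta T$, and we may ignore them.

If $R_j(t)>\delta T$ for some $t\ge0$, or if $|Tz_j|\le1/\delta$, then $\phi_j=O_\delta(T^{-1/2})$. For these indices, \eqref{eq:v} gives, uniformly in $j$ and $t$,
\begin{equation}\label{eq:profile}
R_j(t)=\frac{1+o(1)}{e^{2(t-t_j)}z_j^2+e^{-2(t-t_j)}}.
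\end{equation}
The denominator has minimum $2|z_j|$, attained at $t=t_j+\frac12\log(1/|z_j|)$.

Let $J=\{j:t_j\le T,\ |Tz_j|\le1/\delta\}$. By \eqref{eq:profile}, for large $T$ only indices in $J$ can satisfy $R_j(t)>\delta T$ at a time $t\in[0,T]$. By Theorem~\ref{th:poisson}, the following hold with probability tending to $1$:
\begin{enumerate}
\item $|z_j|\ge T^{-2}$ for all $j\in J$;
\item the numbers $t_j$, $j\in J$, differ from each other and from $T$ by more than $2\log T$.
\end{enumerate}
Indeed, the limiting Poisson process has finitely many points in $[0,1]\times[-1/\delta,1/\delta]$. Almost surely, their second coordinates are nonzero, and their first coordinates are distinct and less than $1$.

By (1) and \eqref{eq:profile}, for $j\in J$ the interval $(t_j,t_j+2\log T)$ contains the minimum point of the denominator, and all times at which $R_j(t)>\delta T$. By (2), these intervals are disjoint and lie in $[0,T]$. Hence $r^{(2)}(g_tq_\theta)\le\delta T$ for all $t\in[0,T]$, and
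$$\max\Big\{\delta,\ \frac1T\max_{0\le t\le T}r^{(1)}(g_tq_\theta)\Big\}=(1+o(1))\max\Big\{\delta,\ \frac1{2\zeta_T}\Big\}.$$
Since $\delta$ is arbitrary and $1/\zeta_T$ is tight, we have, in probability,
\begin{equation}\label{eq:r12}
\frac1T\max_{0\le t\le T}r^{(1)}(g_tq_\theta)-\frac1{2\zeta_T}\to0,\qquad\frac1T\max_{0\le t\le T}r^{(2)}(g_tq_\theta)\to0.
\end{equation}

Next, (T3) with $\beta=\frac32$ and Markov's inequality show that $\ell(g_kq_\theta)\ge1/T$ for all integers $0\le k\le T$, with probability $1-O(T^{-1/2})$. The function $\ell$ is bounded above, and it changes by a factor of at most $e$ in unit time. Thus
\begin{equation}\label{eq:Lambda}
\frac1T\max_{0\le t\le T}\Lambda(g_tq_\theta)\to0\qquad\text{in probability}.
\end{equation}

Finally, Proposition~\ref{pr:dist} has the following equivalent form. For all $A,\veps>0$ there is $\delta>0$ such that, for large $T$ and all $x\in\cQ$,
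$$r^{(1)}(x)\le AT,\quad r^{(2)}(x)\le\delta T,\quad\Lambda(x)\le\delta T\qquad\Longrightarrow\qquad0\le\mathcal K(x)-r^{(1)}(x)\le\veps T.$$
By \eqref{eq:r12} and \eqref{eq:Lambda}, the hypotheses hold for all $x=g_tq_\theta$, $0\le t\le T$, with probability arbitrarily close to $1$, provided that first $A$ and then $T$ are large. Together with \eqref{eq:r12}, this proves \eqref{eq:goal} and the theorem.
\end{proof}

\end{document}
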